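\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\bO}{\overline\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Dom}{Dom}
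\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Forced waves in three-dimensional tanks]{Forced waves in three-dimensional tanks:\\ attractors and the zero viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study internal and inertial waves in a bounded three-dimensional tank with smooth no-slip walls. We assume a non-trapping condition on the reflected rays, and show that it holds for a non-empty open set of tanks. No symmetry is required. We prove that the inviscid spectrum is absolutely continuous apart from a discrete set of eigenvalues, and that the limiting absorption principle holds uniformly in the viscosity $\nu$. The viscous resolvent has norm of exact order $\nu^{-1/3}$. Forced waves reach their steady state by the time $\nu^{-1/3}$, up to a bounded remainder. As $\nu\to0$ this state converges to a distribution which is singular only on the attractor, and the dissipated power tends to a generically positive limit.
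\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}
Small motions of a stratified or rotating fluid under periodic forcing obey an equation of the form
\begin{equation}\label{eq:main}
(i\p_t-P+i\nu Q)U_\nu(t)=fe^{-i\lambda t},\qquad U_\nu(0)=0,
\end{equation}
where $P$ is bounded and self-adjoint, $Q$ is of second order, and $\nu\ge0$ is the viscosity. Reflections at the walls change the wavelength and can focus the energy on \emph{attractors} \cite{Maas}. Colin de Verdi\`ere and Saint-Raymond \cite{CS} explained this in a model where $P$ is a pseudo-differential operator on a closed manifold. In that model, Frantz and Wrochna \cite{FW} studied the joint limit $t\to\infty$, $\nu\to0$ near the time scale $\nu^{-1/3}$, and asked what happens in the presence of a boundary.

We treat the fluid equations themselves, in a three-dimensional tank. Here even the inviscid theory was missing. The results known for planar tanks \cite{DWZ,JW} rest on a reduction to a circle diffeomorphism, which is not available in space. In three dimensions rays can glide along the wall, and the wall is characteristic along entire curves. Moreover, viscosity adds a boundary condition, and with it boundary layers that degenerate on those curves.

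We show that one dynamical assumption, the counterpart of the one in \cite{CdV,FW}, suffices to deal with all of this.

\subsection{Setting and main result}
Let $\Omega\subset\R^3$ be bounded, open and connected, with $C^\infty$ boundary. We consider
\[
\p_tU+iMU+\nabla q-\nu\Delta U=-ife^{-i\lambda t},\qquad \dv u=0,
\]
in either of the following cases, where $p$ is the dispersion relation.
\begin{itemize}
\item[(S)] \emph{Stratified fluid}: $U=(u,\theta)\in\mathbb C^3\times\mathbb C$, $iMU=(-\theta e_3,u_3)$, $p(\xi)=|(\xi_1,\xi_2)|/|\xi|$.
\item[(R)] \emph{Rotating fluid}: $U=u\in\mathbb C^3$, $iMu=e_3\times u$, $p(\xi)=|\xi_3|/|\xi|$.
\end{itemize}
In case (S) a vector $w\in\mathbb C^3$, such as $\nabla q$, is identified with $(w,0)$. The boundary condition is $U=0$ if $\nu>0$ and $u\cdot n=0$ if $\nu=0$.

Let $\cH\subset L^2(\Omega)$ be the orthogonal complement of $\nabla H^1(\Omega)$, and let $\Pi$ be the projection on $\cH$. For $f\in\cH$ the system is \eqref{eq:main}, with
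\[
P=\Pi M\Pi,\qquad Q=-\Pi\Delta,\qquad \Dom Q=\cH\cap H^2\cap H^1_0 .
\]
We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms of $L^2(\Omega)$ and $H^s(\Omega)$. Scalar products are linear in the first argument. For $s>0$ we set $\cH^s=\cH\cap H^s$, and $\cH^{-s}$ is its antidual, with norm $\|\cdot\|_{-s}$. Finally, $R_\nu(z)=(P-i\nu Q-z)^{-1}$.

To describe reflected rays, choose real vector fields $X_1,\dots,X_N$ which generate, over $C^\infty(\bO)$, all vector fields tangent to $\p\Omega$. Set
\[
\pi(x,\xi)=(x,\pi_x\xi),\qquad \pi_x\xi=(X_j(x)\cdot\xi)_{j\le N}.
\]
The closure $Z$ of $\pi(\Omega\times\R^3)$ is a rank three subbundle of $\bO\times\R^N$, the \emph{b-cotangent bundle}. Its points are written $(x,\zeta)$, and over $\Omega$ we identify it with $T^*\Omega$. In coordinates $(r,y)$ with $\p\Omega=\{r=0\}$, its fibre coordinates are $(r\xi_r,\xi_y)$. They do not jump at a reflection. Let $H_p=\nabla p(\xi)\cdot\p_x$.

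\begin{definition}\label{def:ray}
Fix $\lambda\in(0,1)$. Let $\cF\subset T(Z\setminus0)$ be the set of limits of the vectors
\[
|\pi_{x_k}\xi_k|\;d\pi(H_p)(x_k,\xi_k),\qquad x_k\in\Omega,\quad p(\xi_k)\to\lambda .
\]
A \emph{ray} is a locally Lipschitz curve $\rho=(x,\zeta)$ in $Z\setminus0$ with $\dot\rho\in\conv\cF_\rho$ almost everywhere. The frequency $\lambda$ is \emph{non-trapping} if $|\zeta|$ is unbounded on every ray defined on $\R$. The \emph{attractor} $\Lambda^+$ is the set of endpoints $\rho(0)$ of rays defined on $(-\infty,0]$ on which $|\zeta|$ is bounded.
\end{definition}

Inside $\Omega$, rays are reparametrized straight lines following the group velocity. At the wall they reflect or glide. At points of critical slope, where $p(n)=\lambda$, they may also rest while $\zeta$ drifts. Non-trapping says that no ray keeps a bounded wave number in both time directions.

\begin{hypothesis}\label{hyp}
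The frequency $\lambda\in(0,1)$ is non-trapping and is not an eigenvalue of $P$.
\end{hypothesis}

Our first theorem concerns the stationary problem.

\begin{theorem}\label{thm:res}
The non-trapping frequencies form an open set. In this set $P$ has no singular continuous spectrum, and its eigenvalues have finite multiplicity and no accumulation point.

Under Hypothesis \ref{hyp} there is $\delta>0$ such that the following holds for $I=[\lambda-\delta,\lambda+\delta]$ and $\frac12<s\le1$.
\begin{enumerate}
\item The limit $R_0(\omega):=R_0(\omega+i0)$ exists in $B(\cH^s,\cH^{-s})$ for $\omega\in I$. In that norm, $R_\nu(z)$ is bounded and H\"older continuous on $I+i[0,\delta]$, uniformly in $0\le\nu\le1$, and $R_\nu(z)\to R_0(z)$ uniformly in $z$ as $\nu\to0$.
\item For $\omega\in I$ and $0<\nu\le1$,
\[
C^{-1}\nu^{-1/3}\le\|R_\nu(\omega)\|_{B(\cH)}\le C\nu^{-1/3},\qquad \|R_\nu(\omega)\|_{B(\cH^s,\cH)}\le C\nu^{-1/6}.
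\]
\end{enumerate}
\end{theorem}

The steady response and the power it absorbs are
\[
U_{\nu,\infty}=-R_\nu(\lambda)f,\qquad \cD_\nu(f)=\Im\la R_\nu(\lambda)f,f\ra .
\]
For $\nu>0$ we have $\cD_\nu(f)=\nu\|\nabla U_{\nu,\infty}\|^2$, the viscous dissipation rate. The main result is the following.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. Let $f\in\cH\cap C^\infty(\bO)$ and $\frac12<s\le1$. There is $\alpha>0$ such that the following holds for $t\ge1$, with constants independent of $\nu\in[0,1]$.
\begin{enumerate}
\item The solution of \eqref{eq:main} is $U_\nu(t)=e^{-i\lambda t}U_{\nu,\infty}+b_\nu(t)+e_\nu(t)$, where
\[
\|b_\nu(t)\|\le C\|f\|,\qquad \|e_\nu(t)\|_{-s}\le Ct^{-\alpha}\|f\|_s .
\]
For $\nu>0$ and every $j\ge1$ we also have
\[
\|e_\nu(t)\|\le C_j(\nu^{1/3}t)^{-j}\|U_{\nu,\infty}\| .
\]
\item As $\nu\to0$, $U_{\nu,\infty}\to U_{0,\infty}$ in $\cH^{-s}$ and $\sup_{t\ge1}\|e_\nu(t)-e_0(t)\|_{-s}\to0$. Over $\Omega$ we have $\WF(U_{0,\infty})\subset\Lambda^+$.
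\item As $\nu\to0$, $\cD_\nu(f)\to\cD_0(f)$. The limit is positive if and only if $U_{0,\infty}\notin\cH$, and this is the case for all $f$ outside a proper closed subspace.
\item The inviscid energy satisfies $\frac12\|U_0(t)\|^2=\cD_0(f)t+O(t^{1-\alpha})$. For $\nu>0$ we have $\|U_\nu(t)\|^2=O(\min(t,\nu^{-1/3}))$, and
\[
\frac1t\int_0^t\nu\|\nabla U_\nu(t')\|^2dt'\longrightarrow\cD_0(f)\qquad\text{as }\nu\to0,\ \nu^{1/3}t\to\infty .
\]
\end{enumerate}
\end{theorem}

It is not obvious that a smooth three-dimensional tank can be non-trapping, since the condition involves all rays. We construct such tanks.

\begin{theorem}\label{thm:ex}
In both cases (S) and (R), for every $\lambda\in(0,1)$ there is a tank diffeomorphic to a ball for which $\lambda$ is non-trapping. If $\lambda$ is non-trapping for $\Omega$, then all nearby frequencies are non-trapping for all smooth tanks sufficiently $C^2$-close to $\Omega$.
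\end{theorem}

\begin{remark}
Some dynamical assumption is needed: in a rotating ellipsoid the spectrum is pure point \cite{BR,CV}. We do not claim that ours is necessary or generic, and our examples are narrow in one horizontal direction. Theorem \ref{thm:main} shows that the transition to the steady state is over when $t\gg\nu^{-1/3}$. We do not exclude that wall friction completes it earlier for a given $f$.
\end{remark}

\subsection{Bibliographical remarks}
On closed manifolds the inviscid theory is due to \cite{CS}, Colin de Verdi\`ere \cite{CdV} and Dyatlov--Zworski \cite{DZ}. Viscous eigenvalues are studied by Galkowski--Zworski \cite{GZ}. The decomposition in Theorem \ref{thm:main} has the form used in \cite{FW}, where the $L^2\to H^{-1/2-}$ resolvent bound grows like $\nu^{-1/6-}$ and the remainder is estimated for $t\sim\nu^{-1/3-}$.

For planar tanks, Dyatlov--Wang--Zworski \cite{DWZ} proved the inviscid limiting absorption principle under a Morse--Smale condition. They also obtain Lagrangian regularity and absence of eigenvalues, which we do not. J\'ez\'equel--Wang \cite{JW} proved uniform solvability of the stationary viscous problem in analytic planar tanks. They point to the evolution problem and to smooth boundaries as remaining difficulties. Their deformation of the tank along an escape function is related to the vector fields of Section \ref{ss:ex}.

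In three dimensions the spectrum as a set goes back to Ralston \cite{Ralston}. Attractors without axial symmetry have been found by ray tracing and simulation \cite{PMD,FL}. We know of no earlier limiting absorption principle in this setting, even for $\nu=0$. That the dissipated power becomes independent of $\nu$ was derived by Ogilvie \cite{Ogilvie} through formal asymptotics in a planar model, with tides as the motivation.

\subsection{Structure of proofs}
In Section \ref{s:dyn} we show that non-trapping is equivalent to the existence of an escape function on $Z$, as in \cite{CdV}. Since rays may branch, we argue by duality, in the manner of Sullivan \cite{Sullivan}. We then construct the examples.

Section \ref{s:mourre} contains the main step, a Mourre estimate for the non-local operator $P$. We quantize the escape function in Melrose's b-calculus \cite{Melrose} and commute it through the quadratic form of the pressure, following Vasy's treatment of the wave equation \cite{Vasy}. Positivity comes from a matrix-valued defect measure (compare \cite{BL}). An algebraic decomposition of this measure handles transversal, glancing and characteristic boundary points together.

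In Section \ref{s:visc} we run Mourre's differential inequality \cite{Mourre,ABG} with the viscous term included; see Royer \cite{Royer} for dissipative versions of that method. The boundary layers enter only through Lemma \ref{lem:Q}, and we never construct them. The main result is proved in Section \ref{s:time}. Background material is collected in Appendix \ref{app}.

\section{Ray dynamics and escape functions}\label{s:dyn}

\subsection{Escape functions}
An \emph{escape function} at $\lambda$ is a real $a\in C^\infty(Z\setminus0)$, positively homogeneous of degree one, such that for some $\delta_0>0$
\begin{equation}\label{eq:esc}
H_p(a\circ\pi)\ge1\quad\text{on }\Omega\times\{|p-\lambda|\le\delta_0\}.
\end{equation}
The set $\cF$ is dilation invariant and $|\pi_x\xi|\le C|\xi|$. Hence, in the variables $y=(x,\zeta/|\zeta|)$ and $\ell=\log|\zeta|$, it is described by a compact set of triples $(y,\dot y,\dot\ell)$. By compactness, a positive multiple of $a$ satisfies \eqref{eq:esc} if and only if $da>0$ on $\cF$. Also, \eqref{eq:esc} implies $da\ge|\zeta|$ on $\cF$.

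\begin{lemma}\label{lem:dual}
Let $\cK\subset\R^d\times\R^d\times\R$ be compact and $\cK_y=\{(v,w):(y,v,w)\in\cK\}$. Call a Lipschitz curve $(y,\ell)$ a trajectory if $(\dot y,\dot\ell)\in\conv\cK_y$ a.e. Suppose $\sup\ell=+\infty$ on every trajectory defined on $\R$. Then there is $a_0\in C^\infty(\R^d)$ with $v\cdot\nabla a_0(y)+wa_0(y)>0$ on $\cK$.
\end{lemma}

\begin{proof}
\textbf{1.} Trajectories are uniformly Lipschitz, say $|\dot\ell|\le C_0$. Locally uniform limits of trajectories are trajectories, because $y\mapsto\conv\cK_y$ has closed graph and convex values. Hence there is $T$ such that $\max\ell\ge\ell(0)+1$ on every trajectory defined on $[-T,T]$.

On a trajectory defined on $[-S,S]$, apply this repeatedly, starting from time $0$, until the time reached is within $T$ of $\pm S$. This takes at least $S/T-1$ steps. So for some fixed large $S$, every such trajectory satisfies
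\begin{equation}\label{eq:grow}
\max(\ell(S),\ell(-S))\ge\ell(0)+S/T-1-C_0T\ge\ell(0)+1 .
\end{equation}

\textbf{2.} Suppose that $a_0$ does not exist. By the Hahn--Banach theorem there is a probability measure $\mu$ on $\cK$ with $\int(v\cdot\nabla a_0+wa_0)\,d\mu=0$ for all smooth $a_0$. Let $\mu_0$ be its $y$-marginal, and let $V(y)\in\conv\cK_y$ be the conditional mean of $(v,w)$. Taking $a_0=\int\varphi(y,\ell)e^{-\ell}d\ell$, we find
\[
\iint V\cdot\nabla_{y,\ell}\varphi\;d\mu_0\,e^{-\ell}d\ell=0
\]
whenever $\varphi$ is bounded with all its derivatives and vanishes for $\ell$ near $-\infty$.

Let $L=C_0S+1$. Choose a bounded smooth $\chi$ with $\chi=0$ on $(-\infty,-L]$ and $0<\chi'\le1$ elsewhere. Push forward $V$ and $\mu_0\otimes e^{-\ell}d\ell$ by the embedding $(y,\ell)\mapsto\chi(\ell)(1,y)$ of $\{\ell>-L\}$. This gives a finite stationary solution of the continuity equation in $\R^{1+d}$, with bounded velocity. By the superposition principle \cite[Thm.~8.2.1]{AGS}, it is the marginal at every time in $[-S,S]$ of a measure on integral curves of that velocity.

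The curves with $\ell(0)\ge0$ have mass $1$. Almost all of them stay in $\{\ell>-L\}$ and are trajectories. By \eqref{eq:grow} they satisfy $\ell(S)\ge1$ or $\ell(-S)\ge1$, and each of these events has mass $e^{-1}$. Thus $1\le2/e$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:esc}
A frequency $\lambda$ is non-trapping if and only if it has an escape function. In that case, for each $\rho_0\in Z\setminus0$ outside $\Lambda^+$ there is an escape function with $a(\rho_0)<0$.
\end{proposition}

\begin{proof}
Along a ray, an escape function satisfies $\dot a\ge|\zeta|\ge c|a|$. So $a$ is non-zero at some time, and $|a|$ grows exponentially in one time direction. For the converse apply Lemma \ref{lem:dual} and take a multiple of $a=e^\ell a_0(y)$.

Let $\rho_0\notin\Lambda^+$ have direction $y_0$. Add a variable $\tau\in[0,1]$, place the original system at $\tau=0$ with $\dot\tau=0$, and at the points $(y_0,\tau)$ add the velocity
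\[
\dot y=0,\qquad\dot\tau=1-\tau,\qquad\dot\ell=-1 .
\]
A trajectory of the new system defined on $\R$ is of one of three kinds. It is a ray; or it has $\tau>0$ and $\dot\ell=-1$ at all times; or up to some time it is a ray ending on $\R_+\rho_0$. In each case $\sup\ell=+\infty$. Lemma \ref{lem:dual} gives $a_0(y,\tau)$ for which $(1-\tau)a_0(y_0,\tau)$ is strictly increasing on $[0,1]$. Hence $a_0(y_0,0)<0$, and we take a multiple of $e^\ell a_0(y,0)$.
\end{proof}

\subsection{Non-trapping tanks}\label{ss:ex}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\textbf{1.} \emph{Stability.} Condition \eqref{eq:esc} is open in $\lambda$. A diffeomorphism $\kappa$ identifies the b-cotangent bundles of $\Omega$ and $\kappa(\Omega)$, and replaces $p$ by $p({}^td\kappa(x)^{-1}\xi)$. We have $|\nabla_x(a\circ\pi)|\le C|\xi|$ and $|\nabla_\xi(a\circ\pi)|\le C$. So $2a$ remains an escape function when $\kappa$ is $C^2$-close to the identity.

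\textbf{2.} \emph{Linear escape functions.} We look for $a\circ\pi=X\cdot\xi$ with $X$ tangent to $\p\Omega$. The cone $\{p=\lambda\}$ is the null cone of a Lorentzian form. For a suitable $c>0$, in the coordinates
\[
z_1=cx_3+x_1,\qquad z_2=cx_3-x_1,\qquad y=x_2,
\]
the dual form is proportional to $\mathsf q(V)=V_1V_2-V_y^2$. If $p(\xi)=\lambda$, then $V=\nabla p(\xi)$ is null for $\mathsf q$, and $\xi$ is a multiple of $\mathsf q(V,\cdot)$ by a factor of fixed sign; see \eqref{eq:group} below. Since $H_p(X\cdot\xi)=\xi\cdot DX\,V$, it suffices to arrange
\begin{equation}\label{eq:cone}
\mathsf q(DX\,V,V)>0\quad\text{on }\bO,\text{ for all null }V\ne0 .
\end{equation}

Suppose that $D=\{G\ge0\}$ is a compact disc in the $z$-plane, with $dG\ne0$ on $\p D$. Suppose that a planar field $Y$ satisfies $YG=2mG$ with $m$ smooth, and that on $D$
\begin{equation}\label{eq:planar}
\p_2Y_1>0,\qquad\p_1Y_2>0,\qquad\beta:=2\sqrt{\p_2Y_1\,\p_1Y_2}+\dv Y-2m>0 .
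\end{equation}
Then $X=Y+my\p_y$ is tangent to the boundary of the smooth tank $\Omega=\{y^2<d^2G(z)\}$. For null $V$ we have $V_1V_2=V_y^2\ge0$ and
\[
2\mathsf q(DX\,V,V)=\p_2Y_1V_2^2+\p_1Y_2V_1^2+(\dv Y-2m)V_1V_2+O(d)|V|^2 .
\]
So \eqref{eq:cone} holds for small $d>0$. It remains to construct $G$ and $Y$.

\textbf{3.} \emph{The first two inequalities.} For small $\ep>0$ let
\[
\phi=2\ep(z_1-2z_1^3),\qquad w=z_2-\phi(z_1),\qquad G=1-z_1^2-w^2,
\]
and let $Y$ be the field
\[
\dot z_1=z_1^3-z_1+\ep w,\qquad\dot w=w-w^3-\ep z_1+3\phi G .
\]
Then $YG=2mG$ with $m=z_1^2-w^2-3w\phi$. The identity $(2-3z_1^2)\phi+(z_1^3-z_1)\phi'=2\ep z_1$ gives, in $C^1$,
\[
Y_1=z_1^3-z_1+\ep z_2+O(\ep^2),\qquad Y_2=z_2-z_2^3+\ep z_1+O(\ep^2).
\]
Hence $\p_2Y_1>0$ and $\p_1Y_2>0$.

For $\ep=0$ the field has five zeros in $D$, all non-degenerate. For small $\ep$ its zeros are therefore the origin and the four points of $\p D$ where the angular velocity $z_1w-\ep$ vanishes. At the origin $\dv Y=m=0$, so $\beta>0$. At the two zeros near $(\pm1,0)$ we have $\beta=1+O(\ep)$. At the two zeros $z^\pm$ near $(0,\pm1)$,
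\[
m=-1+O(\ep),\qquad\p_1G\,\p_2G=4z_1w-4w^2\phi'=-4\ep+O(\ep^2).
\]
Fix $\ep$ small. Both quantities are then negative at $z^\pm$.

\textbf{4.} \emph{Correction at $z^\pm$.} Let $\chi\ge0$ be a cutoff equal to $1$ near $z^\pm$ and supported where $m<0$ and $\p_1G\,\p_2G<0$. For $L,\tau>0$ add to $Y$ the field
\[
L\tau\chi\arctan(G/\tau)\,(\p_2G\,\p_1+\p_1G\,\p_2).
\]
It vanishes on $\p D$, and it adds to $m$ the smooth non-positive function
\[
L\chi\,\p_1G\,\p_2G\;\frac{\arctan(G/\tau)}{G/\tau}.
\]
So $YG<0$ on $\supp\chi\cap\{G>0\}$, and no zeros are created. The derivatives $\p_2Y_1$ and $\p_1Y_2$ change by non-negative terms plus $O(L\tau)$. At $z^\pm$ the changes are exactly $L(\p_2G)^2$ and $L(\p_1G)^2$, while $\dv Y-2m$ is unchanged. Take $L$ large and then $\tau$ small. The first two inequalities in \eqref{eq:planar} persist, and now $\beta>0$ at every zero of $Y$.

\textbf{5.} \emph{Choice of the thickness.} The flow $\Phi_t$ of $Y$ is a planar cooperative system, so each orbit in $D$ converges to a zero \cite{Hirsch}. Indeed, the linearized flow preserves the quadrants $\pm[0,\infty)^2$. The velocity either enters one of them and stays there, or its components never change sign. In both cases $z_1$ and $z_2$ are eventually monotone.

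It follows that $\beta$ has positive mean for every invariant probability measure. By the Krylov--Bogolyubov argument, $\beta_T=T^{-1}\int_0^T\beta\circ\Phi_t\,dt$ is positive on $D$ for large $T$. The function $\psi=\int_0^T(1-t/T)\beta\circ\Phi_t\,dt$ satisfies $Y\psi=\beta_T-\beta$. Replacing $G$ by $e^{-\psi}G$ replaces $\beta$ by $\beta_T$, which gives \eqref{eq:planar}. Finally, $(z_1,w,ye^{\psi/2}/d)$ maps the resulting tank onto the unit ball.
\end{proof}

\section{Positive commutator estimates up to the boundary}\label{s:mourre}

\subsection{Reduction to the pressure}
The matrix $M$ is Hermitian with spectrum $\{0,\pm1\}$. Let $\Gamma$ be the $3\times3$ velocity block of $(M-\lambda)^{-1}$, and let $g$ be its entrywise real part:
\[
\text{(S)}\quad g=\Gamma=\diag\Big(-\frac1\lambda,-\frac1\lambda,\frac\lambda{1-\lambda^2}\Big),\qquad
\text{(R)}\quad g=\diag\Big(\frac\lambda{1-\lambda^2},\frac\lambda{1-\lambda^2},-\frac1\lambda\Big).
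\]
For real $\xi\ne0$ we have $g\xi\cdot\xi=0$ exactly when $p(\xi)=\lambda$. Differentiating the identity $(M-p(\xi))^{-1}\xi\cdot\xi=0$ gives
\begin{equation}\label{eq:group}
-2g\xi=|(M-\lambda)^{-1}\xi|^2\,\nabla p(\xi)\qquad\text{when }p(\xi)=\lambda .
\end{equation}

Write $\Pi^\perp=1-\Pi=\nabla K$, where $Kv\in H^1$ has mean zero. The \emph{pressure} of $U\in\cH$ is $q=KMU$, so that
\[
(M-\lambda)U=(P-\lambda)U+\nabla q .
\]
A \emph{Weyl sequence} is a sequence in $\cH$ with $\|U_k\|=1$, $U_k\rightharpoonup0$ and $(P-\lambda)U_k\to0$. Its pressures tend to zero weakly in $H^1$ and strongly in $L^2$, and
\begin{equation}\label{eq:weyl}
U_k=(M-\lambda)^{-1}\nabla q_k+o(1),\qquad\sup_{\|\varphi\|_1\le1}|\la\Gamma\nabla q_k,\nabla\varphi\ra|\to0 .
\end{equation}
The next lemma expresses the absence of surface waves. Such waves do occur when rotation and stratification are combined \cite{CV2}.

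\begin{lemma}\label{lem:trace}
For every Weyl sequence, the distance in $H^1$ from $q_k$ to $H^1_0$ tends to zero.
\end{lemma}

\begin{proof}
\textbf{1.} Let $n\perp\eta$ be real unit vectors. For $v\in H^1(\R_+)$ put $\nabla_\eta v=iv\eta+v'n$ and
\[
\mathcal N(v)=\sup_{\|\varphi\|_{H^1}\le1}|\la\Gamma\nabla_\eta v,\nabla_\eta\varphi\ra| .
\]
We claim that $\mathcal N(v)=0$ implies $v=0$. Such a $v$ solves an ODE with characteristic polynomial $\kappa\mapsto g(\eta+\kappa n)\cdot(\eta+\kappa n)$. This polynomial is real, has degree at most two, and is not identically zero because $g$ is Lorentzian. So if $v\ne0$, it is a multiple of $e^{i\kappa r}$ for a root with $\Im\kappa>0$.

Put $\xi=\eta+\kappa n$ and $u=\Gamma\xi\ne0$. With the bilinear dot product, the equation gives $u\cdot\xi=0$ and the natural boundary condition gives $u\cdot n=0$. Hence $u$ is a complex multiple of the real vector $n\times\eta$. In case (S), $\xi=g^{-1}u$ is then a multiple of a real vector, which contradicts $\Im\kappa>0$. In case (R), $0=\xi\cdot u=(M-\lambda)u\cdot u=-\lambda\,u\cdot u\ne0$. The claim follows.

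The map $v\mapsto v(0)$ is weakly continuous on $H^1(\R_+)$. By weak compactness, for each $\ep>0$ there is therefore $C_\ep$, independent of $n$ and $\eta$, with
\[
|v(0)|\le\ep\|v\|_{H^1}+C_\ep\mathcal N(v).
\]

\textbf{2.} In a half-space, apply this to each tangential frequency $|\eta|\ge1$, after rescaling the normal variable by $|\eta|$. Plancherel's theorem gives
\[
\|q\|_{H^{1/2}(\p)}\le C\ep\|q\|_{H^1}+CC_\ep\sup_{\|\varphi\|_{H^1}\le1}|\la\Gamma\nabla q,\nabla\varphi\ra|+C\|q\|_{L^2(\p)} .
\]

\textbf{3.} Cover $\p\Omega$ by finitely many charts so small that flattening the boundary changes $\Gamma$ by at most $\ep/C_\ep$. Take subordinate real cutoffs with $\sum\chi_j^2\le1$, and with equality on $\p\Omega$. By Rellich's theorem, the second property in \eqref{eq:weyl} also holds for $\chi_jq_k$, and $q_k\to0$ in $L^2(\p\Omega)$. Thus
\[
\|\chi_jq_k\|_{H^{1/2}(\p\Omega)}\le C\ep\|\chi_j\nabla q_k\|+o(1),
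\]
with $C$ independent of the covering. Square and sum over $j$. Since $[(1-\Delta_{\p\Omega})^{1/2},\chi_j]$ is bounded on $L^2(\p\Omega)$, we get $\limsup\|q_k\|_{H^{1/2}(\p\Omega)}\le C\ep$. As $\ep$ is arbitrary, the traces tend to zero in $H^{1/2}$, which is the assertion.
\end{proof}

\subsection{Commutators with b-operators}
The classes $\Psi^k_b$ and $\Psi^k_{b,h}$ are recalled in Appendix \ref{app}. Scalar operators act on vectors componentwise, so they commute with $M$.

\begin{lemma}\label{lem:comm}
Let $A\in\Psi_b^1$ be symmetric.
\begin{enumerate}
\item $T=\Pi A\Pi^\perp$ is bounded, uniformly for $A$ in bounded subsets of $\Psi^1_b$.
\item $A_\Pi=\Pi A$ is self-adjoint on $\cH\cap\Dom A\supset\cH^1$. The operator $P$ preserves this domain, and all iterated commutators of $P$ with $A_\Pi$, and of $\Pi$ with $A$, are bounded.
\item For $U\in\cH$ with velocity $u$ and pressure $q$,
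\begin{equation}\label{eq:comm}
\la i[P,A_\Pi]U,U\ra=-2\Re\la i[\nabla,A]q,u\ra .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We compute on the core $C^\infty(\bO)$. Let $\cA$ be the $*$-algebra generated by $\Psi_b^0$, the entries of $\Pi$ and $K$, and the operators with kernels in $C^\infty(\bO\times\bO)$. By \eqref{eq:nabla},
\[
A\Pi^\perp=\nabla AK+S,\qquad S:=-[\nabla,A]K,
\]
and $S$ has entries in $\cA$. Hence $T=\Pi S$, which proves (1). Let $E$ be the projection on constants. Then
\[
[\Pi,A]=T-T^*,\qquad[K,A]=-EAK+KS+KT^*,
\]
and $EA$ has a smooth kernel. So the elements of $\cA$ preserve $\Dom A$, and $[\cA,A]\subset\cA$. The self-adjoint operator $A-T-T^*$ commutes with $\Pi$ and restricts to $A_\Pi$ on $\cH$. This proves (2).

Finally, $[P,A_\Pi]=TM-\Pi MT^*$ on $\cH$, and $TMU=T\nabla q=-\Pi[\nabla,A]q$. This gives (3).
\end{proof}

\subsection{The Mourre estimate}
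Let $a$ be an escape function at $\lambda$. Convolve it in each fibre $Z_x$ with a fixed smooth, radial, compactly supported probability density. The result $\tilde a$ is a classical symbol with leading term $a$. Set
\[
A_h=\frac1{2h}\big(\Op_h(\tilde a)+\Op_h(\tilde a)^*\big).
\]
For each $h$, $A_h\in\Psi_b^1$ has principal symbol $a$, smoothed on the scale $|\zeta|\sim1/h$. The smoothing matters. Waves can concentrate at points of critical slope with bounded $\zeta$, so bounded $\zeta$ does not give a compact error.

By \eqref{eq:div} and \eqref{eq:chain},
\begin{equation}\label{eq:Bh}
i[\nabla,A_h]=\mathbf B_h\nabla+h^{-1}\mathbf B_h',\qquad\mathbf B_h,\ \mathbf B'_h\in\Psi^0_{b,h}.
\end{equation}
The principal symbol of $\mathbf B_h$ is the real matrix $\mathbf b$ given by
\[
\mathbf b(x,\zeta)\xi=\sum_j\p_{\zeta_j}\tilde a\;\nabla_x(X_j\cdot\xi)+\frac{\zeta\cdot\pi_x\xi}{\la\zeta\ra^2}\,\nabla_x\tilde a .
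\]
It is smooth on the fibrewise radial compactification $\overline Z$. For $\rho\in\overline Z$ over $x$, define $E_\rho\subset\R^3$ as follows. If $\rho$ is finite, $E_\rho=\ker\pi_x$. If $\rho$ is at infinity in the direction $\zeta$, then $E_\rho=\{\xi:\pi_x\xi\in\R\zeta\}$.

\begin{lemma}\label{lem:pos}
If $\xi\in E_\rho$ and $g\xi\cdot\xi=0$, then $-2\,\mathbf b(\rho)\xi\cdot g\xi\ge|(M-\lambda)^{-1}\xi|^2$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$. By \eqref{eq:group} we must show $\nabla p(\xi)\cdot\mathbf b\xi\ge1$. The left side is even in $\xi$.

If $\pi_x\xi\ne0$, we may thus assume that $\rho$ is at infinity in the direction $\pi_x\xi$. Then $\mathbf b\xi=\nabla_x(a\circ\pi)(x,\xi)$, and we use \eqref{eq:esc}, extended to $\bO$ by continuity.

If $\pi_x\xi=0$, then $x\in\p\Omega$ and $\xi$ is normal to the wall. In this case
\[
\nabla p(\xi)\cdot\mathbf b\xi=\gamma\cdot\p_\zeta\tilde a,\qquad\gamma_j:=H_p(X_j\cdot\xi)(x,\xi).
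\]
Every point $(x,\zeta')$ with $\zeta'\in Z_x\setminus0$ is a limit of points $\pi(x_k,\xi_k)$ with $x_k\in\Omega$ and $|\xi_k|\to\infty$. Indeed, if $\zeta'=(\sigma,\eta)$ in boundary coordinates, take $r\xi_r=\sigma+\sqrt r$, $\xi_y=\eta$ and $r\to0$. The directions of $\xi_k$ tend to that of $\pm\xi$. So the vertical vector $|\zeta'|\gamma$ belongs to $\cF_{(x,\zeta')}$.

Hence $\gamma\in Z_x$, and $\gamma\cdot\p_\zeta a\ge1$ on all of $Z_x\setminus0$. Since $a$ is Lipschitz on $Z_x$, this inequality passes to the convolution $\tilde a$. It extends to infinity by continuity.
\end{proof}

\begin{proposition}\label{prop:mourre}
There is $h>0$ such that, with $A=A_h$ and $B=i[P,A_\Pi]$, every Weyl sequence satisfies $\liminf\la BU_k,U_k\ra\ge\frac12$.
\end{proposition}

\begin{proof}
\textbf{1.} Suppose not. For each $h$ pick a sufficiently late term $U_h$ of a Weyl sequence that violates the bound. By Lemma \ref{lem:trace} we can arrange that its pressure $q_h$ satisfies
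\[
\|q_h\|\le h^2,\qquad\operatorname{dist}_{H^1}(q_h,H^1_0)+\|(P-\lambda)U_h\|\le h,
\]
and, by \eqref{eq:comm}, that $-2\Re\la i[\nabla,A_h]q_h,u_h\ra<\frac12$. In particular \eqref{eq:weyl} holds as $h\to0$.

Along a subsequence there is a non-negative Hermitian matrix of measures $(\mu_{jl})$ on $\overline Z$ such that
\[
\la\Op_h(c)\p_jq_h,\p_lq_h\ra\to\int c\,d\mu_{jl},\qquad c\in C^\infty(\overline Z).
\]
This is the usual construction of a defect measure. It uses only the symbol calculus and $L^2$ boundedness. Write $\mu=\mathbf m\operatorname{tr}\mu$, where $\mathbf m\ge0$ is a matrix function.

\textbf{2.} We derive three properties of $\mathbf m$, valid almost everywhere. Let $C=\Op_h(c)$. By \eqref{eq:chain}, $C\nabla q_h=\nabla Cq_h+o(1)$ in $L^2$, and $Cq_h$ is bounded in $H^1$.

\emph{The matrix $\mathbf m$ is real.} We have $\la\p_j\varphi,\p_l\psi\ra=\la\p_l\varphi,\p_j\psi\ra$ for $\varphi\in H^1$ and $\psi\in H^1_0$. Taking $\varphi=Cq_h$ and $\psi=q_h+o(1)$ gives $\mu_{jl}=\mu_{lj}$.

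\emph{We have $\operatorname{tr}(g\mathbf m)=0$.} This follows from \eqref{eq:weyl} with $\varphi=Cq_h$, since $\mathbf m$ is real.

\emph{The range of $\mathbf m(\rho)$ lies in $E_\rho$.} If $c$ vanishes for large $|\zeta|$, then
\[
\|CX_jq_h\|=O(h^{-1}\|q_h\|)\to0 .
\]
This gives the claim at finite points. Next, the operators
\[
\Op_h(\zeta_l/\la\zeta\ra)X_j-\Op_h(\zeta_j/\la\zeta\ra)X_l
\]
belong to $\Psi^0_{b,h}$, because their leading symbols cancel. Applied to $q_h$ they tend to zero. So at infinity, every $\xi$ in the range of $\mathbf m$ satisfies $\zeta_l\,X_j\cdot\xi=\zeta_j\,X_l\cdot\xi$, which is the claim there.

\textbf{3.} The real symmetric matrix $\mathbf m^{1/2}g\mathbf m^{1/2}$ has trace zero. It therefore has zero diagonal in some orthonormal basis $(v_i)$. With $\xi_i=\mathbf m^{1/2}v_i$ we obtain
\[
\mathbf m=\sum_i\xi_i\otimes\xi_i,\qquad\xi_i\in E_\rho,\qquad g\xi_i\cdot\xi_i=0 .
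\]
By \eqref{eq:Bh}, \eqref{eq:weyl} and Lemma \ref{lem:pos},
\begin{align*}
\lim\big(-2\Re\la i[\nabla,A_h]q_h,u_h\ra\big)&=\int\sum_i(-2\,\mathbf b\xi_i\cdot g\xi_i)\,d\operatorname{tr}\mu\\
&\ge\int\sum_i|(M-\lambda)^{-1}\xi_i|^2\,d\operatorname{tr}\mu=\lim\|U_h\|^2=1 .
\end{align*}
Both integrands are linear in $\mathbf m$, so no measurable choice of the $\xi_i$ is needed. This contradicts the choice of $U_h$.
\end{proof}

From now on $A$ and $B$ are as in Proposition \ref{prop:mourre}. By the virial theorem \cite[\S7.2]{ABG}, $\la BU,U\ra=0$ for every eigenvector $U$ of $P$. An orthonormal sequence of eigenvectors with eigenvalues tending to $\lambda$ would be a Weyl sequence. So the eigenvalues near $\lambda$ have finite total multiplicity.

Assume now Hypothesis \ref{hyp}. Every normalized sequence with $(P-\lambda)U_k\to0$ is then weakly null, and so a Weyl sequence. Arguing by contradiction, we find $C$ such that
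\begin{equation}\label{eq:mourre}
B\ge\tfrac14-C(P-\lambda)^2 .
\end{equation}

\section{Spectral analysis and the zero viscosity limit}\label{s:visc}

In the rest of the paper we assume Hypothesis \ref{hyp}.

\subsection{The viscous term}
The operators $P$ and $A_\Pi$ do not preserve the no-slip condition. The following estimates compensate for this.

\begin{lemma}\label{lem:Q}
Let $U,V\in\Dom Q$, $\omega\in[0,1]$ and $0<\nu\le1$. Then
\begin{equation}\label{eq:ell}
\|(P-\omega)U\|+\nu\|U\|_2\le C\big(\|(P-\omega\pm i\nu Q)U\|+\nu^{1/2}\|U\|_1\big).
\end{equation}
For symmetric $A'$ in a bounded subset of $\Psi_b^1$,
\begin{equation}\label{eq:QA}
\la QU,A'V\ra=\la\nabla U,\nabla A'V\ra+O(\|U\|_2\|V\|).
\end{equation}
In particular,
\begin{equation}\label{eq:QAcomm}
|\la AU,QV\ra-\la QU,AV\ra|\le C\big(\|U\|_1\|V\|_1+\|U\|_2\|V\|+\|U\|\|V\|_2\big).
\end{equation}
\end{lemma}

\begin{proof}
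Let $W=(P-\omega)U$. Then $W\in\cH$ and $\|W\|_1\le C\|U\|_1$. Green's formula and the trace inequality \eqref{eq:stokes} give
\[
\nu|\la QU,W\ra|=\nu|\la\Delta U,W\ra|\le C\nu\|U\|_1^2+C\big(\nu^{1/2}\|U\|_1\big)\big(\nu\|U\|_2\big)^{1/2}\|W\|^{1/2}.
\]
Expand $\|W\pm i\nu QU\|^2$, and use $\|U\|_2\le C\|QU\|$ and Young's inequality. This gives \eqref{eq:ell}.

By Lemma \ref{lem:comm}(1), $\Pi A'V=A'V+O(\|V\|)$ in $L^2$. Since $A'V\in H^1_0$, integration by parts gives \eqref{eq:QA}. Then \eqref{eq:QAcomm} follows, because $A$ is symmetric and $[\nabla,A]$ maps $H^1$ to $L^2$.
\end{proof}

\subsection{Uniform limiting absorption}

\begin{proof}[Proof of Theorem \ref{thm:res}, except part (2)]
\textbf{1.} For $z\in I+i[0,\delta]$, $0\le\ep\le\delta$ and $0\le\nu\le1$, with $\nu+\Im z+\ep>0$, let
\[
L=P-z-i\nu Q-i\ep B .
\]
Suppose $LU=f$ or $L^*U=f$. By \eqref{eq:ell},
\[
\|(P-\Re z)U\|+\nu\|U\|_2\le C\big(\|f\|+(\ep+\Im z)\|U\|+\nu^{1/2}\|U\|_1\big).
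\]
When $\nu=0$, the terms containing $\nu$ are absent here and below. Taking the imaginary part of $\la U,f\ra$ and using \eqref{eq:mourre}, we get
\[
\nu\|\nabla U\|^2+(\Im z+\tfrac\ep4)\|U\|^2\le|\Im\la U,f\ra|+C\ep\big(\|f\|^2+\delta^2\|U\|^2+\nu\|U\|_1^2\big).
\]
For small $\delta$ the last two terms are absorbed. Therefore
\begin{equation}\label{eq:quad}
\begin{aligned}
\nu\|U\|_1^2+(\ep+\Im z)\|U\|^2&\le C\big(|\Im\la U,f\ra|+\ep\|f\|^2\big),\\
\nu^2\|U\|_2^2&\le C\big(|\Im\la U,f\ra|+\|f\|^2\big).
\end{aligned}
\end{equation}
In particular $L$ is invertible, and $\|L^{-1}\|\le C/\ep$.

\textbf{2.} Let $f\in\cH^1$, $U=L^{-1}f$ and $V=(L^*)^{-1}f$. Both lie in $\Dom A_\Pi$. For $\nu>0$ this is because they lie in $\Dom Q$, and for $\nu=0$ because $[L,A_\Pi]$ is bounded. For any $\tau\in\R$,
\begin{multline*}
\la U,(A_\Pi-\tau)f\ra-\la(A_\Pi-\tau)f,V\ra\\
=-i\la BU,V\ra-i\ep\la[B,A_\Pi]U,V\ra-i\nu\big(\la AU,QV\ra-\la QU,AV\ra\big).
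\end{multline*}
Since $\p_\ep\la L^{-1}f,f\ra=i\la BU,V\ra$, \eqref{eq:QAcomm} yields
\begin{multline}\label{eq:diff}
|\p_\ep\la L^{-1}f,f\ra|\le\|(A_\Pi-\tau)f\|(\|U\|+\|V\|)+C\ep\|U\|\|V\|\\
+C\nu\big(\|U\|_1\|V\|_1+\|U\|_2\|V\|+\|U\|\|V\|_2\big).
\end{multline}

\textbf{3.} Let $f\in\cH^s$ with $\|f\|_s\le1$. Extend $f$ to $\R^3$, mollify at scale $\ep$, restrict to $\Omega$ and apply $\Pi$. This gives $f_\ep\to f$ in $\cH$, with
\[
\|f_\ep\|\le C,\qquad\|f_\ep\|_1+\|\p_\ep f_\ep\|\le C\ep^{s-1}.
\]
If $s=1$ we simply take $f_\ep=f$. Set $F_\nu(z,\ep)=\la L^{-1}f_\ep,f_\ep\ra$. By \eqref{eq:quad} and \eqref{eq:diff} with $\tau=0$,
\[
|\p_\ep F_\nu|\le C\ep^{s-3/2}(1+|F_\nu|).
\]
The factor $\ep^{s-3/2}$ is integrable, and $|F_\nu(z,\delta)|\le C$. By Gronwall's lemma $F_\nu$ is bounded. Hence, when $\nu+\Im z>0$,
\begin{equation}\label{eq:approx}
|F_\nu(z,\ep)-\la R_\nu(z)f,f\ra|\le C\ep^{s-1/2}.
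\end{equation}
Also $|\p_zF_\nu|\le C/\ep$, by \eqref{eq:quad}. Optimizing in $\ep$ and polarizing, we see that $R_\nu(z)$ is uniformly bounded and uniformly H\"older continuous of exponent $\frac{2s-1}{2s+1}$. In particular $R_0(\omega+i0)$ exists, and \eqref{eq:approx} extends to it.

\textbf{4.} Fix $\ep>0$, and write $L_\nu$ for $L$. For $W\in\Dom Q$,
\[
L_\nu^{-1}L_0W=W+i\nu L_\nu^{-1}QW\to W\qquad\text{as }\nu\to0 .
\]
So $L_\nu^{-1}\to L_0^{-1}$ strongly, and by equicontinuity this is uniform in $z$. The $f_\ep$ range over a precompact subset of $\cH$. Hence $F_\nu(z,\ep)\to F_0(z,\ep)$ uniformly in $z$ and $f$. Together with \eqref{eq:approx}, this proves (1).

By (1) and Stone's formula, the spectrum of $P$ is purely absolutely continuous near $\lambda$. We showed above that non-trapping frequencies form an open set, in which eigenvalues are locally finite in number, counted with multiplicity. The first paragraph of the theorem follows.
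\end{proof}

\subsection{Sharp bounds in the energy norm}
We need plane waves. Let $p(\xi)=\omega\in I$, $|\xi|=1$ and $\phi\in C_c^\infty(\Omega)$. There are $W_k(\phi)\in\cH\cap C^\infty_c(\Omega)$ such that, as $k\to\infty$,
\begin{equation}\label{eq:plane}
\begin{gathered}
\|W_k(\phi)-\phi e^{ik\xi\cdot x}\mathbf e(\xi)\|_j=O(k^{j-1}),\qquad j=0,1,2,\\
k\|(P-\omega)W_k(\phi)\|\le\|\nabla p(\xi)\cdot\nabla\phi\|+O(k^{-1}).
\end{gathered}
\end{equation}
Here $\mathbf e(\eta)$ is a unit eigenvector of the compression of $M$ to $\eta^\perp$, for the simple eigenvalue $p(\eta)$. It is chosen smooth and homogeneous of degree zero near $\R_+\xi$.

To construct $W_k$, cut $\mathbf e$ off away from $[1,\infty)\xi$ and set $w=\mathbf e(D)(\phi e^{ik\xi\cdot x})$ on $\R^3$. Then $Mw-p(D)w$ is a gradient. The velocity part of $w$ is the curl of a potential obtained from it by a Fourier multiplier. Multiply this potential, and $\theta$ in case (S), by a cutoff in $\Omega$ equal to $1$ near $\supp\phi$. This changes $w$ by $O(k^{-\infty})$ and gives $W_k$. Taylor expansion of $\mathbf e$ and $p$ at $k\xi$ gives \eqref{eq:plane}.

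\begin{proof}[Proof of Theorem \ref{thm:res}(2)]
By \eqref{eq:plane}, $\|(P-i\nu Q-\omega)W_k\|\le C(k^{-1}+\nu k^2)$. The choice $k\sim\nu^{-1/3}$ gives the lower bound.

For the upper bounds let $U=R_\nu(\omega)f$, $\ep=\nu^{1/3}$ and $A^\ep=J_\ep^*AJ_\ep$, with $J_\ep$ from Appendix \ref{app}. The families $\ep A^\ep$, $A^\ep$ and $\ep^{-1}(A-A^\ep)$ are bounded in $\Psi_b^0$, $\Psi_b^1$ and $\Psi_b^2$ respectively. Apply \eqref{eq:comm} to $A$ and to $A^\ep$. Since $\|q\|_2\le C\|U\|_1$, \eqref{eq:nabla} gives
\[
\la BU,U\ra=2\Im\la(P-\omega)U,A^\ep U\ra+O(\ep\|U\|_1\|U\|).
\]
Here $(P-\omega)U=f+i\nu QU$, and by \eqref{eq:QA},
\[
\nu|\la QU,A^\ep U\ra|\le C\nu\ep^{-1}\|U\|_1^2+C\nu\|U\|_2\|U\| .
\]
Insert this in \eqref{eq:mourre} and use \eqref{eq:ell}. For small $\delta$, Young's inequality gives
\[
\|U\|^2\le C\big(\|f\|^2+|\la f,A^\ep U\ra|+(\nu\ep^{-1}+\ep^2)\|U\|_1^2\big).
\]
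Since $\nu\|U\|_1^2\le C|\la f,U\ra|$, we conclude that
\[
\|U\|^2\le C\|f\|^2+C\nu^{-1/3}\big(|\la\ep A^\ep f,U\ra|+|\la f,U\ra|\big).
\]
The last bracket is at most $C\|f\|\|U\|$, which gives the first upper bound. The operators $\ep\Pi A^\ep$ are uniformly bounded on $\cH^s$. So by part (1) the bracket is also at most $C\|f\|_s^2$, which gives the second.
\end{proof}

\subsection{The inviscid steady state}

\begin{proposition}\label{prop:D}
For $f\in\cH^1$, $\cD_0(f)=0$ if and only if $R_0(\lambda)f\in\cH$. The non-negative quadratic form $\cD_0$ does not vanish identically on $\cH\cap C_c^\infty(\Omega)$.
\end{proposition}

\begin{proof}
If $U=R_0(\lambda)f\in\cH$, then $f=(P-\lambda)U$ and $\la U,f\ra$ is real.

Conversely, suppose $\cD_0(f)=0$ and $f\ne0$. Take $\nu=0$ and $z=\lambda$ in the definition of $L$. For $\tau\in\R$ set
\[
\varrho=\|(A_\Pi-\tau)f\|+\|f\|,\qquad y(\ep)=|\Im\la L^{-1}f,f\ra|+\ep\varrho^2 .
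\]
By \eqref{eq:approx}, $y(0+)=0$. By \eqref{eq:quad} and \eqref{eq:diff}, $|y'|\le C\varrho\,\ep^{-1/2}y^{1/2}+Cy$. Hence $y\le C\varrho^2\ep$, and \eqref{eq:quad} gives $\|L^{-1}f\|\le C\varrho$. Letting $\ep\to0$ we get $R_0(\lambda)f\in\cH$ and
\begin{equation}\label{eq:shift}
\|R_0(\lambda)f\|\le C\big(\|(A_\Pi-\tau)f\|+\|f\|\big),
\end{equation}
with $C$ independent of $\tau$ and $f$.

Suppose now that $\cD_0$ vanishes on $\cH\cap C_c^\infty(\Omega)$. Fix $x_0\in\Omega$ and a unit $\xi$ with $p(\xi)=\lambda$. Let $\phi=\phi_0((x-x_0)/r)$, where $\phi_0\ge0$ is a bump function and $r$ is small. Apply \eqref{eq:shift} to $f=W_k(\phi)$ with $\tau=ka(x_0,\xi)$. The solutions $U_k=R_0(\lambda)W_k(\phi)$ satisfy
\[
\limsup k^{-1}\|U_k\|\le C\|(a(\cdot,\xi)-a(x_0,\xi))\phi\|\le Cr^{5/2}.
\]
For $\psi\in C_c^\infty(\Omega)$ we have $\la W_k(\phi),W_k(\psi)\ra=\la U_k,(P-\lambda)W_k(\psi)\ra$. By \eqref{eq:plane},
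\[
|\la\phi,\psi\ra|\le Cr^{5/2}\|\nabla p(\xi)\cdot\nabla\psi\| .
\]
Choose $\psi=1$ on $\supp\phi$, equal to a fixed bump function in the direction $\nabla p(\xi)$ times a bump function of width $O(r)$ in the two transverse directions. The last norm is then $O(r)$. We get $r^3\le Cr^{7/2}$, which fails for small $r$.
\end{proof}

\begin{proposition}\label{prop:WF}
If $f\in\cH\cap C^\infty(\bO)$, then $\WF(R_0(\lambda)f)\subset\Lambda^+$ over $\Omega$.
\end{proposition}

\begin{proof}
Let $\rho_0\in T^*\Omega\setminus0$ lie outside $\Lambda^+$. Build $A$ from an escape function with $a(\rho_0)<0$, as Proposition \ref{prop:esc} allows. All iterated commutators of $P$ with $A_\Pi$ are bounded, and \eqref{eq:mourre} is a strict Mourre estimate at $\lambda$. Under these conditions, the theorems of Mourre and Jensen \cite{Mourre,Jensen} state that for $j\ge1$ the operators
\[
\la A_\Pi\ra^{-1}R_0(z)\la A_\Pi\ra^{-1},\qquad\la A_\Pi\ra^{j-1}\mathbf 1_{(-\infty,0)}(A_\Pi)R_0(z)\la A_\Pi\ra^{-j}
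\]
are bounded uniformly for $z\in\lambda+i(0,1]$. Our $f$ lies in the domain of every power of $A_\Pi$.

For $(x',\xi)$ near $\rho_0$ consider the wave packet
\[
\psi_k=\chi(x)k^{3/4}e^{ik\xi\cdot x-k|x-x'|^2/2}v,
\]
where $v$ is a constant vector and $\chi\in C_c^\infty(\Omega)$ equals $1$ near the base point of $\rho_0$. Let $\tau=ka(x',\xi)\le-ck$. In the interior, $A$ is a classical pseudo-differential operator with principal symbol $a$. So $\|(A-\tau)^j\psi_k\|\le C_jk^{j/2}$ for all $j$.

Commute the factors $A-\tau$ to the right in $(\Pi(A-\tau))^j\Pi$, using Lemma \ref{lem:comm}(2). This gives $\|(A_\Pi-\tau)^j\Pi\psi_k\|\le C_jk^{j/2}$. By the spectral theorem,
\[
\|\la A_\Pi\ra\mathbf 1_{[0,\infty)}(A_\Pi)\Pi\psi_k\|=O(k^{-\infty}),\qquad\|\la A_\Pi\ra^{-j}\Pi\psi_k\|=O(k^{-j}).
\]
Hence $\la R_0(z)f,\psi_k\ra=O(k^{-\infty})$, uniformly in $z$ and $(x',\xi)$. Let $z\to\lambda$. By the wave packet characterization of the wave front set \cite[Ch.~3]{Folland}, $\rho_0\notin\WF(R_0(\lambda)f)$.
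\end{proof}

\section{Long-time analysis of the forced equation}\label{s:time}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{1.} \emph{The decomposition.} Let $S_\nu(t)=\mathbf 1_{t>0}\,e^{-it(P-i\nu Q)}$, which is a contraction. For $\nu>0$,
\[
U_\nu(t)=e^{-i\lambda t}U_{\nu,\infty}+S_\nu(t)R_\nu(\lambda)f,\qquad\int e^{it\omega}S_\nu(t)\,dt=-iR_\nu(\omega).
\]
Take $\chi\in C_c^\infty(\R)$ supported in $I$ and equal to $1$ near $\lambda$. Set
\[
\kappa(t)=\frac1{2\pi}\int e^{-it\omega}\frac{1-\chi(\omega)}{\omega-\lambda}\,d\omega,\qquad\Theta_\nu(\omega)=\chi(\omega)\frac{R_\nu(\omega)-R_\nu(\lambda)}{\omega-\lambda}f .
\]
The function $\kappa$ is bounded and rapidly decreasing. Split $R_\nu(\omega)R_\nu(\lambda)f$ with $\chi$ and $1-\chi$, and use the resolvent identity. This gives the decomposition in (1), with
\[
b_\nu=\kappa*(S_\nu f),\qquad e_\nu(t)=i\kappa(t)R_\nu(\lambda)f+\frac1{2\pi i}\int e^{-it\omega}\Theta_\nu(\omega)\,d\omega .
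\]
We use the same formulas for $\nu=0$. Clearly $\|b_\nu(t)\|\le\|\kappa\|_{L^1}\|f\|$.

\textbf{2.} \emph{Estimates in $\cH^{-s}$.} Let $\alpha_0=\frac{2s-1}{2s+1}$. By Theorem \ref{thm:res}(1), $\|\Theta_\nu(\omega)\|_{-s}\le C|\omega-\lambda|^{\alpha_0-1}\|f\|_s$, and $\Theta_\nu\to\Theta_0$ pointwise off $\lambda$. By dominated convergence, $e_\nu\to e_0$ in $\cH^{-s}$ uniformly in $t$. By the Trotter--Kato theorem $S_\nu(t)\to S_0(t)$ strongly, so the decomposition passes to $\nu=0$.

For $|\omega-\lambda|\ge2\eta$ we also have
\[
\|\Theta_\nu(\omega+\eta)-\Theta_\nu(\omega)\|_{-s}\le C\eta^{\alpha_0}|\omega-\lambda|^{-1}\|f\|_s .
\]
So the integral of the left side over $\R$ is at most $C\eta^\alpha\|f\|_s$ for any $\alpha<\alpha_0$. The shift $\eta=\pi/t$ changes the sign of $e^{-it\omega}$, and we obtain $\|e_\nu(t)\|_{-s}\le Ct^{-\alpha}\|f\|_s$.

\textbf{3.} \emph{Estimate in $\cH$.} Let $\eta=\nu^{1/3}$. For $W\in\cH$, Plancherel's theorem gives
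\[
\int_\R\|R_\nu(\omega+i\eta)W\|^2d\omega\le\pi\eta^{-1}\|W\|^2 .
\]
We have $R_\nu(\omega)=(1-i\eta R_\nu(\omega))R_\nu(\omega+i\eta)$. So by Theorem \ref{thm:res}(2),
\[
\int_I\|R_\nu(\omega)W\|^2d\omega\le C\eta^{-1}\|W\|^2 .
\]
The same holds for the adjoint. Use these bounds for the outer factors of $R_\nu(\omega)^{l+1}$ and the operator norm for the others. For $0\le l\le j$ and $j\ge1$ this gives
\[
\int_I|\la R_\nu(\omega)^{l+1}W,W'\ra|\,d\omega\le C_j\eta^{-j}\|W\|\|W'\| .
\]
Now $\Theta_\nu=-\chi R_\nu(\omega)U_{\nu,\infty}$. Integrating by parts $j$ times in $\omega$ gives the last estimate in (1).

Parts (2) and (3) now follow from step 2, Theorem \ref{thm:res}(1), and Propositions \ref{prop:D} and \ref{prop:WF}. For (3), note that the null set of a continuous non-negative quadratic form is a closed subspace.

\textbf{4.} \emph{Energy balance.} We have
\[
\tfrac12\|U_\nu(t)\|^2+\nu\int_0^t\|\nabla U_\nu\|^2dt'=\Im\int_0^t\la f,e^{i\lambda t'}U_\nu(t')\ra\,dt' .
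\]
The steady state contributes $\cD_\nu(f)t$ to the right side, and $e_\nu$ contributes $O(t^{1-\alpha})$. The function $e^{i\lambda t}\kappa(t)$ is rapidly decreasing and has integral zero, so it is the derivative of an integrable function. Hence $b_\nu$ contributes $O(1)$. Thus, uniformly in $\nu\in[0,1]$,
\[
\tfrac12\|U_\nu(t)\|^2+\nu\int_0^t\|\nabla U_\nu\|^2dt'=\cD_\nu(f)t+O(t^{1-\alpha}).
\]
For $\nu>0$ we also have $\|U_\nu(t)\|\le2\|U_{\nu,\infty}\|\le C\nu^{-1/6}\|f\|_s$. These two facts and (3) give (4).
\end{proof}

\appendix
\section{Preliminaries on the Stokes operator and the b-calculus}\label{app}

\subsection{Basic estimates}
By regularity for the Neumann problem, $K:H^j\to H^{j+1}$ and $\Pi:H^j\to H^j$ are bounded for $j\ge0$. The operator $Q$ is self-adjoint, and $\la QU,U\ra=\|\nabla U\|^2\ge c\|U\|_1^2$. We also use the Stokes regularity estimate (see \cite[Ch.~I]{Temam}) and the trace inequality:
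\begin{equation}\label{eq:stokes}
\|U\|_2\le C\|QU\|,\qquad\|w\|^2_{L^2(\p\Omega)}\le C\|w\|\|w\|_1 .
\end{equation}

\subsection{b-pseudo-differential operators}
We refer to \cite{Melrose} and \cite[\S\S2--3]{Vasy} for the calculus $\Psi_b^k$, and to \cite[\S3]{GW} for its semiclassical version $\Psi^k_{b,h}$. We allow all symbols in $S^k(Z)$, and use the following facts.

The classes $\Psi^k_{b,h}$ form a filtered $*$-algebra. The principal symbol takes values in $S^k/hS^{k-1}$, respects products and adjoints, and has kernel $h\Psi^{k-1}_{b,h}$. It sends $\frac ih[\cdot,\cdot]$ to the Poisson bracket. There is a quantization $\Op_h$ with $\Op_h(1)=1$. Functions in $C^\infty(\bO)$ belong to $\Psi_{b,h}^0$, and $-ihX_j\in\Psi^1_{b,h}$ has symbol $\zeta_j$.

Elements of $\Psi^0_{b,h}$ are uniformly bounded on $L^2(\Omega)$. All these operators preserve $C^\infty(\bO)$ and its subspace of functions vanishing on $\p\Omega$. In the interior they are ordinary pseudo-differential operators, which we take properly supported there. Finally, let $C\in\Psi_{b,h}^k$ have symbol $c(r,y,\sigma,\eta)$ in a boundary chart, where $\sigma=r\xi_r$. Then
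\begin{equation}\label{eq:normal}
[\p_r,C]=C_0-ihC_1\p_r,
\end{equation}
where $C_0\in\Psi^k_{b,h}$ has symbol $\p_rc$ and $C_1\in\Psi_{b,h}^{k-1}$ has symbol $\p_\sigma c$. For $h=1$ all these statements hold uniformly for bounded families.

We record some consequences. Symbols are extended to $\bO\times\R^N$ by orthogonal projection on the fibres of $Z$. The symbol calculus gives
\begin{equation}\label{eq:div}
C=-ih\sum_j\Op_h\big(\zeta_j\la\zeta\ra^{-2}c\big)X_j\quad\text{modulo }\Psi^{k-1}_{b,h}.
\end{equation}
For every smooth vector field $Y$ on $\bO$,
\begin{equation}\label{eq:chain}
[Y,C]=\Op_h(Y\cdot\nabla_xc)-ih\sum_j\Op_h(\p_{\zeta_j}c)[Y,X_j]
\end{equation}
modulo $h\Psi^{k-1}_{b,h}+h^2\Psi^{k-2}_{b,h}\nabla$. For tangent $Y$ this is the Poisson bracket formula. For $Y=\p_r$ it is \eqref{eq:normal} together with the chain rule: if $X_j=\alpha_jr\p_r+\beta_j\cdot\p_y$, then $\zeta_j=\alpha_j\sigma+\beta_j\cdot\eta$ and
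\[
[\p_r,X_j]=\alpha_j\p_r+(\p_r\alpha_j)r\p_r+(\p_r\beta_j)\cdot\p_y .
\]
The formula passes from $Y$ to $\varphi Y$ because $[\varphi Y,C]=\varphi[Y,C]+[\varphi,C]Y$. So it holds in general.

For $h=1$, \eqref{eq:div} and \eqref{eq:chain} give
\begin{equation}\label{eq:nabla}
C,\ [\nabla,C]\in\Psi_b^{k-1}\nabla+\Psi_b^{k-1}\qquad\text{for }C\in\Psi_b^k .
\end{equation}
Thus $\Psi_b^0$ is bounded on $H^1$ and on $H^1_0$, and by interpolation on $H^s$ for $0\le s\le1$. Also, $\Psi_b^1$ maps $H^1$ to $L^2$, and $H^2\cap H_0^1$ to $H_0^1$.

Let $J_\ep=\Op_1(\chi(\ep\zeta))$, where $\chi$ is compactly supported and equals $1$ near $0$. The families $\ep J_\ep$, $J_\ep$ and $\ep^{-1}(1-J_\ep)$ are bounded in $\Psi_b^{-1}$, $\Psi_b^0$ and $\Psi_b^1$ respectively. For $A\in\Psi^1_b$, the commutators $[A,J_\ep]$ are therefore uniformly bounded on $L^2$ and tend to zero strongly. By Friedrichs' mollifier argument, a symmetric $A\in\Psi_b^1$ is essentially self-adjoint on $C^\infty(\bO)$. Its closure is also denoted by $A$.

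\begin{thebibliography}{99}

\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{ABG} W.~Amrein, A.~Boutet de Monvel, V.~Georgescu, \emph{$C_0$-groups, commutator methods and spectral theory of $N$-body Hamiltonians}, Birkh\"auser, 1996.

\bibitem{BR} G.~Backus, M.~Rieutord, Completeness of inertial modes of an incompressible non-viscous fluid in a corotating ellipsoid, arXiv:1606.02114.

\bibitem{BL} N.~Burq, G.~Lebeau, Mesures de d\'efaut de compacit\'e, application au syst\`eme de Lam\'e, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 34 (2001), 817--870.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Spectral theory of pseudodifferential operators of degree 0 and an application to forced linear waves, \emph{Anal. PDE} 13 (2020), 1521--1537.

\bibitem{CS} Y.~Colin de Verdi\`ere, L.~Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, \emph{Comm. Pure Appl. Math.} 73 (2020), 421--462.

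\bibitem{CV} Y.~Colin de Verdi\`ere, J.~Vidal, The spectrum of the Poincar\'e operator in an ellipsoid, arXiv:2305.01369.

\bibitem{CV2} Y.~Colin de Verdi\`ere, J.~Vidal, On gravito-inertial surface waves, arXiv:2402.12992.

\bibitem{DWZ} S.~Dyatlov, J.~Wang, M.~Zworski, Mathematics of internal waves in a two-dimensional aquarium, \emph{Anal. PDE} 18 (2025), 1--92.

\bibitem{DZ} S.~Dyatlov, M.~Zworski, Microlocal analysis of forced waves, \emph{Pure Appl. Anal.} 1 (2019), 359--384.

\bibitem{FL} B.~Favier, S.~Le Diz\`es, Inertial wave super-attractor in a truncated elliptical cone, arXiv:2401.05071.

\bibitem{Folland} G.~B.~Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{FW} N.~Frantz, M.~Wrochna, Long-time evolution of forced waves in the low viscosity regime, arXiv preprint, August 2025.

\bibitem{GZ} J.~Galkowski, M.~Zworski, Viscosity limits for zeroth-order pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 75 (2022), 1798--1869.

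\bibitem{GW} O.~Gannot, J.~Wunsch, Semiclassical diffraction by conormal potential singularities, arXiv:1806.01813.

\bibitem{Hirsch} M.~W.~Hirsch, Systems of differential equations which are competitive or cooperative. I, \emph{SIAM J. Math. Anal.} 13 (1982), 167--179.

\bibitem{Jensen} A.~Jensen, Propagation estimates for Schr\"odinger-type operators, \emph{Trans. Amer. Math. Soc.} 291 (1985), 129--144.

\bibitem{JW} M.~J\'ez\'equel, J.~Wang, Stationary internal waves in a two-dimensional aquarium at low viscosity, arXiv:2601.07391.

\bibitem{Maas} L.~Maas, D.~Benielli, J.~Sommeria, F.-P.~Lam, Observation of an internal wave attractor in a confined, stably stratified fluid, \emph{Nature} 388 (1997), 557--561.

\bibitem{Melrose} R.~B.~Melrose, Transformation of boundary problems, \emph{Acta Math.} 147 (1981), 149--236.

\bibitem{Mourre} E.~Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, \emph{Comm. Math. Phys.} 78 (1981), 391--408.

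\bibitem{Ogilvie} G.~I.~Ogilvie, Wave attractors and the asymptotic dissipation rate of tidal disturbances, \emph{J. Fluid Mech.} 543 (2005), 19--44.

\bibitem{PMD} G.~Pillet, L.~Maas, T.~Dauxois, Internal wave attractors in 3D geometries: a dynamical systems approach, arXiv:1911.00939.

\bibitem{Ralston} J.~Ralston, On stationary modes in inviscid rotating fluids, \emph{J. Math. Anal. Appl.} 44 (1973), 366--383.

\bibitem{Royer} J.~Royer, Mourre's method for a dissipative form perturbation, arXiv:1411.7705.

\bibitem{Sullivan} D.~Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976), 225--255.

\bibitem{Temam} R.~Temam, \emph{Navier--Stokes equations. Theory and numerical analysis}, North-Holland, 1977.

\bibitem{Vasy} A.~Vasy, Propagation of singularities for the wave equation on manifolds with corners, \emph{Ann. of Math.} 168 (2008), 749--812.

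\end{thebibliography}

\end{document}
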